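\documentclass[a4paper,oneside,12pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Err}{\mathcal{E}}
\DeclareMathOperator{\rise}{rise}
\DeclareMathOperator{\drop}{drop}

\title{The critical exponents of the contact process on a randomly stretched line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the contact process on $\Z$ with i.i.d.\ rates, at any strength of disorder. We show that the logarithms of all extinction and crossing times are given by one additive potential, up to polylogarithmic errors. When the edges have random lengths with tail index $\alpha>1$, $\alpha\ne2$, and transmission decays exponentially with length, this yields the exact critical exponents. With $\gamma=\min\{\alpha,2\}$, the critical process survives until time $t$ with probability $(\log t)^{-\beta+o(1)}$, where $\beta=(2\gamma-1-\sqrt{4\gamma-3})/2$. For general environments of finite variance we prove that either critical extinction times are at most quasi-polynomial, or the behaviour is that of Fisher's infinite-randomness fixed point.
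\end{abstract}

\maketitle

{\footnotesize Keywords: contact process; random environment; stretched lattice; critical exponents; infinite randomness}

\section{Introduction}

\subsection{Model and main results}

This article describes the contact process at and near its critical point in a one-dimensional random environment, without any small or large parameter.

Let $(X_x)_{x\in\Z}$ and $(\xi_x)_{x\in\Z}$ be independent i.i.d.\ sequences of nonnegative random variables with finite means. We regard $\xi_x$ as the length of the edge $\langle x,x+1\rangle$. Given these variables and $\lambda>0$:
\begin{itemize}
\item the infection passes along $\langle x,x+1\rangle$, in each direction, at rate $\lambda e^{-\xi_x}$;
\item an infected site $x$ recovers at rate $e^{-X_x}$.
\end{itemize}
Write $\P_\lambda$ for the joint law of the environment and the process. Let $\tau$ be the extinction time when only the origin is infected at time $0$. Let $\tau_L$ be the extinction time of the process restricted to $\{0,\dots,L-1\}$ and started fully infected. Set
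\[
\theta(\lambda)=\P_\lambda(\tau=\infty),\qquad \lambda_c=\inf\{\lambda:\theta(\lambda)>0\}.
\]
We will see in Lemma~\ref{l:drift} that $0<\lambda_c<\infty$.

Gomes, Hil\'ario, de Lima and Mountford \cite{GHLM} established a phase transition for the contact process on a long-range random graph, by comparison with a lattice stretched by lengths having $1+\varepsilon$ moments. We ask what the transition looks like in such a stretched medium. The answer is a continuous family of universality classes with explicit exponents. For $\gamma\in(1,2]$ put
\begin{equation}\label{e:beta}
\beta=\beta(\gamma)=\frac{2\gamma-1-\sqrt{4\gamma-3}}{2}\in(0,1).
\end{equation}

\begin{theorem}\label{t:1}
Suppose that $\E X_0^2<\infty$ and that $\P(\xi_0>y)\sim cy^{-\alpha}$ as $y\to\infty$, with $c>0$, $\alpha>1$ and $\alpha\neq2$. Let $\gamma=\min\{\alpha,2\}$. There is a nondegenerate centred $\gamma$-stable L\'evy process $Z$ without positive jumps (a Brownian motion if $\gamma=2$) such that, under $\P_{\lambda_c}$,
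\begin{equation}\label{e:psi}
L^{-1/\gamma}\log\tau_L\ \Longrightarrow\ \sup_{0\le x\le y\le1}\big(Z(y)-Z(x)\big).
\end{equation}
The critical process dies out, and
\begin{equation}\label{e:decay}
\P_{\lambda_c}(\tau>t)=(\log t)^{-\beta+o(1)}\qquad(t\to\infty).
\end{equation}
If moreover $\xi_0$ has a bounded nonincreasing density on $[0,\infty)$, then
\begin{equation}\label{e:order}
\theta(\lambda)=(\lambda-\lambda_c)^{\beta/(\gamma-1)+o(1)}\qquad(\lambda\downarrow\lambda_c).
\end{equation}
\end{theorem}

One may take $X_0=0$, and one may multiply all lengths by an arbitrarily small constant. For $\alpha>2$ the exponents are $1/2$ and $(3-\sqrt5)/2$, which are those of Fisher's fixed point \cite{Fisher}. Our second result says that, for finite variance, no other kind of activated scaling exists.

\begin{theorem}\label{t:2}
If $X_0$ and $\xi_0$ have finite variances, exactly one of the following holds:
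\begin{enumerate}
\item[(i)] $\E_{\lambda_c}[\log^+\tau_L]=O(\log^7L)$;
\item[(ii)] \eqref{e:psi} and \eqref{e:decay} hold with $\gamma=2$.
\end{enumerate}
Alternative (ii) holds whenever $\E\exp(X_0^{1/8})+\E\exp(\xi_0^{1/8})=\infty$.
\end{theorem}

Both results rest on Theorem~\ref{t:3} below, which requires no moment assumption.

\begin{remark}
We do not decide between (i) and (ii) for weak bounded disorder. According to the Harris criterion \cite{ABHarris}, this should depend on a critical exponent of the homogeneous process. Our proofs use that nearest-neighbour paths cannot pass each other without meeting, so they do not cover the long-range graph of \cite{GHLM}.
\end{remark}

\subsection{Model and definitions}

Fix $\Lambda\ge\max\{1,\lambda\}$ and divide all rates by $\Lambda$. This does not affect the statements above. We represent the site $x$ by the \emph{cell} $[x,x+\frac12]$ and the edge $\langle x,x+1\rangle$ by the cell $[x+\frac12,x+1]$. The rate of a cell $c$ is $e^{-\omega_c}$, with \emph{weight} $\omega_c\ge0$.

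An \emph{interval} is a closed interval with endpoints in $\frac12\Z$, possibly a single point. Intervals are \emph{disjoint} if they share no cell. We write $|I|$ for the length, $I\vee J$ for the convex hull, and
\[
\|I\|=10+\sum_{c\subset I}(1+\omega_c),\qquad S(I)=\sum_{\text{sites }c\subset I}\omega_c-\sum_{\text{edges }c\subset I}\omega_c .
\]

We use the graphical representation on $\Z\times\mathbb R$, with Poisson recovery marks and directed Poisson arrows; see \cite{Lig99}. Its law given the environment is $P$, and it is invariant under reversing time and all arrows. A \emph{path} is an infection path, and a path \emph{in $I$} visits only sites of $I$. A \emph{crossing} of $I$ is a path that traverses all the edges of $I$, from left to right unless stated otherwise. We say that $I$ has a \emph{rung} during $[s,t]$ if it has a crossing in each direction within that time.

Let $\tau^v_I$ be the supremum of the $t$ such that there is a path in $I$ during all of $[0,t]$. Let $\tau^h_I$ be the first $t$ such that $I$ has a crossing within $[0,t]$. By time reversal, the direction of the crossing does not affect the law of $\tau^h_I$. These times are $0$ if $I$ has no site, respectively no edge. Define
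\[
A(I)=\log\max\{1,E\tau^v_I\},\qquad B(I)=\log\max\{1,E\tau_I^h\}.
\]
Both increase with $I$ and are continuous in the weights. A site has $(A,B)=(\omega_c,0)$ and an edge has $(A,B)=(0,\omega_c)$. The \emph{dual} of a statement is obtained by exchanging $A$ with $B$ and sites with edges.

Given a function $W$ of intervals, let $\Err(I)$ be the largest of the numbers
\begin{gather*}
|W[p,q]-W[p,z]-W[z,q]|,\qquad |W(c)-S(c)|,\\
\big|A(J)-\max_{J'\subset J}W(J')\big|,\qquad \big|B(J)+\min_{J'\subset J}W(J')\big|,
\end{gather*}
over all points $p\le z\le q$, cells $c$ and intervals $J$ in $I$.

\begin{theorem}\label{t:3}
There are a translation-invariant continuous function $W(I)$ of the weights in $I$ and a universal constant $C$ with the following property. If the site weights and the edge weights are independent i.i.d.\ sequences in $[0,\infty)$, then for every $I$ and $t\ge1$,
\[
\P\big(\Err(I)>Ct\log^6\|I\|\big)\le e^{-t}.
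\]
\end{theorem}

\subsection{Related works}

Survival of the contact process in a random environment on $\Z$ was studied by Bramson, Durrett and Schonmann \cite{BDS}, Liggett \cite{Lig92}, and Newman and Volchan \cite{NV}. Extinction on one-dimensional random graphs is treated in \cite{GHLM}, using the stretched lattices of \cite{HSST}. It is also treated by Jahnel, L\"uchtrath and M\"onch \cite{JLM}, using a comparison with a random walk in a random environment. These works give sufficient conditions for survival or extinction and do not describe the critical point.

In the physics literature, Hooyberghs, Igl\'oi and Vanderzande \cite{HIV1} applied Fisher's strong-disorder renormalization to the contact process. They conjectured the exponents of the case $\gamma=2$ for strong disorder. For weaker disorder they proposed continuously varying exponents, with either polynomial or logarithmically slow dynamics \cite{HIV1,HIV2}. The simulations of Vojta and Dickison \cite{VD} support universality instead. For finite variance, Theorem~\ref{t:2} excludes any growth $\log\tau_L\approx L^\psi$ with $\psi>0$ other than Fisher's.

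For spin chains with L\'evy-type disorder, the scale $L^{1/\alpha}$ was predicted in \cite{KLRKI}. A related one-parameter family of fixed points was derived non-rigorously by Juh\'asz \cite{Juhasz} for stretched exponential interactions. We know of no published proof of Theorem~\ref{t:1} for any $\alpha$.

Fisher's picture has been proved for the continuum random field Ising chain by Collin, Giacomin and Hu \cite{CGH}. Cheliotis \cite{Cheliotis} proved that $(3-\sqrt5)/2$ is the persistence exponent of the Brownian landscape, and the case $\gamma=2$ of our Lemma~\ref{l:stable} is a variant of his result. The reduction in Lemma~\ref{l:chain} is the decimation rule of \cite{Fisher,HIV1}, used here as an inequality.

\subsection{Summary of the paper}

\noindent{\bf Finding cut-points: }
An interval that is hard to cross contains points at which extinction times factorize. An interval where the infection lives long contains points at which crossing times factorize. This holds in every environment (Section~\ref{s:cut}).
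\medskip

\noindent{\bf Building the potential: }
We define superadditive functions $F$ and $F^*$, which are lower bounds for $W$ and $-W$. Repeated cutting shows that $F+F^*$ is nearly zero. Each cut uses up a record of an i.i.d.\ sequence, so few cuts are needed. This replaces the assumption of strong disorder (Section~\ref{s:ren}).
\medskip

\noindent{\bf Controlling the potential: }
Its drift vanishes at $\lambda_c$, and its fluctuations are stable, Brownian or polylogarithmic (Section~\ref{s:env}).
\medskip

\noindent{\bf Computing the exponents: }
The growth of an infected interval in the limiting landscape is exactly solvable (Section~\ref{s:stable}). We then combine successive scales (Section~\ref{s:proof}).

\section{Crossing events, cut-points}\label{s:cut}

In this section the environment is fixed, $n\ge10$, and all intervals satisfy $\|I\|\le n$. Constants $c,C$ here and in Section~\ref{s:ren} are universal. We set $\kappa=C_0\log^3n$, with $C_0$ a large universal constant.

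A point $z\in I$ is an \emph{$A$-cut-point of $I$ at level $u$, with error $e$,} if
\begin{equation}\label{e:cut}
(A[p,q]-u)^+\le (A[p,z]-u)^++(A[z,q]-u)^++e\quad\text{for all $p\le z\le q$ in $I$.}
\end{equation}
When the error is not mentioned it is $\kappa$. Changing the level by $d$ increases the error by at most $|d|$. We define $B$-cut-points dually. The next two lemmas contain the information on the dynamics that Theorem~\ref{t:3} needs.

\begin{lemma}\label{l:merge}
If $I_1,I_2\subset I$ are disjoint, then $A(I)\ge A(I_1)+A(I_2)-B(I)-\kappa$. The dual statement also holds.
\end{lemma}

\begin{lemma}\label{l:split}
Let $J\subset I$ and $0\le u\le B(J)$. There is $\tilde J\subset J$ with $B(\tilde J)\ge u-\kappa$ and $A(\tilde J)\le u+\kappa$, whose endpoints are $A$-cut-points of $I$ at level $u$. The dual statement also holds.
\end{lemma}

If $I'$ and $I''$ are the parts of $I$ on the two sides of $\tilde J$, cutting twice gives
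\begin{equation}\label{e:three}
A(I)-u\le(A(I')-u)^++(A(I'')-u)^++3\kappa .
\end{equation}
Also, if $T\subset I_1\cap I_2$, the dual statement applied to $T$ gives
\begin{equation}\label{e:overlap}
B(I_1\cup I_2)\le B(I_1)+B(I_2)-\min\{A(T),B(I_1),B(I_2)\}+\kappa .
\end{equation}

We turn to the proofs, beginning with three elementary facts.

First, the tails of $\tau_I^v$ and $\tau_I^h$ are submultiplicative. Hence, for $t\ge1$,
\begin{equation}\label{e:tails}
P(\tau^v_I\le t)\le te^{-A(I)},\qquad P(\tau_I^v>t)\le\min\big\{e^{A(I)}/t,\ 2^{1-te^{-A(I)}/2}\big\},
\end{equation}
and likewise for $\tau^h_I$ and $B(I)$.

Second, $A(I),B(I)\le3n$. For $A$, require a recovery at every site and no arrow during one time unit. For $B$, require an arrow on the $i$-th edge during the $i$-th time unit, and no recovery at each intermediate site during the two relevant units. Each event has probability at least $e^{-2n}$, and \eqref{e:tails} applies.

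Third, two paths that exchange their order must meet. This gives:
\begin{quote}
(R) If two paths stay in $I$ during $[s,t]$ and $I$ has a rung during $[s,t]$, then the start of either path is joined to the end of the other.
\end{quote}

\begin{proof}[Proof of Lemma~\ref{l:merge}]
Let $t=20ne^{B(I)}$ and $p=5t^2e^{-A(I_1)-A(I_2)}$. By \eqref{e:tails}, $I$ has no rung during $[jt,(j+1)t]$ with probability at most $e^{-6n}\le p/5$. By \eqref{e:tails} and the independence of $I_1$ and $I_2$, there is no path in $I$ during $[jt,(j+2)t]$ with probability at most $4p/5$. So (R) gives $P(\tau^v_I\le mt)\le mp$ for integers $m\ge1$.

If $p\le1/2$, it follows that $e^{A(I)}\ge t/(8p)$, which is the claim. Otherwise $\min_iA(I_i)\le\log(4t)$, and the claim follows from $A(I)\ge\max_iA(I_i)$.

For the dual, define $t$ and $p$ dually. A crossing of $I$ within $[0,mt]$ either contains a path in $I$ during some $[jt,(j+1)t]$, or crosses both $I_1$ and $I_2$ within some $[jt,(j+2)t]$. Thus $P(\tau_I^h\le mt)\le mp$, and we conclude in the same way.
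\end{proof}

For $u\ge0$, call a site \emph{$u$-active in $I$} if the process restricted to $I$ and started from that site alone is alive at time $e^u$ with probability at least $1/(8n)$. A union bound and \eqref{e:tails} show that
\begin{equation}\label{e:inactive}
\text{if $J\subset I$ has no site that is $u$-active in $I$, then } A(J)\le u+1 .
\end{equation}

\begin{lemma}\label{l:site}
If $x$ is $u$-active in $I$, both endpoints of its cell are $B$-cut-points of $I$ at level $u$, with error $C\log n$.
\end{lemma}

\begin{proof}
For $s\le e^u$, some site $y$ has $P((x,0)\to(y,s))\ge1/(8n^2)$. By time reversal and independence, $P((x,0)\to(x,2s))\ge(8n^2)^{-2}$.

Let $z$ be an endpoint of the cell and let $p\le z\le q$. Put $t_1=e^{\max\{B[p,z],u\}}$ and $t_2=e^{\max\{B[z,q],u\}}$. We may assume that both intervals contain edges and, by reflection, that $t_1\ge t_2$. Since $P(\tau^h_{[z,q]}\le2t_2)\ge1/2$, there is a deterministic $v\le3t_2$ with
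\[
P\big(0\le v-\tau^h_{[z,q]}\le e^u\big)\ge e^u/(6t_2).
\]
Let $s_1=\tau^h_{[p,z]}$. Let $s_2$ be the latest starting time of a crossing of $[z,q]$ that ends by time $s_1+v$. By time reversal, with probability at least $e^u/(12t_2)$ we have $s_1\le2t_1$ and $0\le s_2-s_1\le e^u$.

Here $s_1$ is a stopping time and, given $s_1$, $s_2$ is a stopping time for reversed time. So the marks in $(s_1,s_2)$ are still Poisson, and $(x,s_1)\to(x,s_2)$ has conditional probability at least $(8n^2)^{-2}$. Thus $P(\tau^h_{[p,q]}\le5t_1)\ge cn^{-4}e^u/t_2$. By \eqref{e:tails}, $e^{B[p,q]}\le Cn^4t_1t_2e^{-u}$, as required.
\end{proof}

\begin{lemma}\label{l:edge}
Let $\langle m,m+1\rangle$ be an edge of $I$ and let $u\ge0$. Suppose that, for each $t\in[e^u,2e^u]$, the probability of a path in $I$ from $\{x>m\}\times\{0\}$ to $\{x\le m\}\times\{t\}$ is at most $9/10$. Then both endpoints of the cell of this edge are $A$-cut-points of $I$ at level $u$, with a universal error $C_1$.
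\end{lemma}

\begin{proof}
Let $z$ be such an endpoint and let $p\le z\le q$. Put $t_1=e^{\max\{A[p,z],u\}}$ and $t_2=e^{\max\{A[z,q],u\}}$. We may assume that both intervals contain sites. By time reversal the hypothesis is invariant under reflection, so we may also assume $t_1\ge t_2$.

Let $\zeta$ be the process in $[p,z]$, fully infected at time $0$. Let $s_1$ be the supremum of the times at which $m\in\zeta$. For a deterministic $v$, let $\hat\zeta$ be the process in $[z,q]$ run backwards in time from full occupancy at time $s_1+v$. Let $s_2$ be the infimum of the times at which $m+1\in\hat\zeta$. The two processes use disjoint sets of marks. As in the previous proof, we can choose $v\le4t_2$ so that the event
\[
G=\{\zeta\text{ lasts at most }2t_1,\ \ \hat\zeta\text{ lasts at most }2t_2,\ \ e^u\le s_2-s_1\le2e^u\}
\]
has probability at least $e^u/(12t_2)$.

On $G$, consider a path $\pi$ in $[p,q]$ during $[-3t_1,7t_1]$. After time $s_1$, a path that is in $\zeta$ cannot reach $m$, so it dies with $\zeta$. Hence $\pi$ avoids $\zeta$ from time $s_1$ on.

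We claim that $\pi(s_1)>m$. Suppose not. If $\pi\le m$ throughout $[0,s_1]$, then $\pi(s_1)\in\zeta_{s_1}$. Otherwise consider its last jump from $m+1$ to $m$ before $s_1$. After that jump it must meet the path of $\zeta$ that occupies $m$ just before $s_1$, and again $\pi(s_1)\in\zeta_{s_1}$. Both cases are contradictory.

Symmetrically, $\pi(s_2)\le m$, and $\pi$ avoids $\hat\zeta$ up to time $s_2$.

Now resample independently the marks that drive the two processes. For $\zeta$, these are the recoveries at infected sites and the arrows between sites of $[p,z]$ whose tail is infected. For $\hat\zeta$ they are the time-reversed analogues. Each selection is predictable in its own direction of time. So the new configuration is Poisson and independent of $(\zeta,\hat\zeta)$.

The portion of $\pi$ during $[s_1,s_2]$ is a path of the new configuration from $\{x>m\}$ to $\{x\le m\}$. By hypothesis, with conditional probability at least $1/10$ there is no such path. Therefore $P(\tau^v_{[p,q]}\le10t_1)\ge ce^u/t_2$, and \eqref{e:tails} finishes the proof.
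\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:split}]
All rates are at most $1$, so Lemmas~\ref{l:site} and~\ref{l:edge} apply at level $0$ to every site and every edge. Hence a single point serves as $\tilde J$ when $u\le\kappa/2$, in both statements. Assume $u>\kappa/2$.

Let $\kappa_0$ be the error in Lemma~\ref{l:site}, $r=\lceil\log_2n\rceil+1$ and $d=r\kappa_0+4$. We may assume $rd\le\kappa/2$. We work in rounds. A round starts with an interval $J'$ and a level $u'\le B(J')$, initially $J$ and $u$. Put $v=u'-d$. While $J'$ contains sites that are $v$-active in $I$, remove the cell of a median one, leaving two intervals.
\begin{itemize}
\item If both have $B\ge v$, start a new round with the shorter one and the level $v$.
\item Otherwise Lemma~\ref{l:site} shows that one of them has $B\ge B(J')-\kappa_0$. Continue the round with that one.
\end{itemize}
The second move halves the number of active sites, so it occurs at most $r$ times in a round. Hence $B(J')\ge v+4$ throughout the round. The first move halves the length, so there are at most $r$ rounds.

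We end with a level $v\in[u-\kappa/2,u]$ and an interval $\tilde J$ that has no $v$-active site and satisfies $B(\tilde J)\ge v+4$. Trim it so that its end cells are edges. By \eqref{e:inactive}, $A(\tilde J)\le v+1$.

Fix $t\in[e^v,2e^v]$. The probability that some path in $I$ during $[0,t]$ starts in $\tilde J$ is at most $1/8$. By time reversal the same holds for ending in $\tilde J$. A right-to-left crossing of $\tilde J$ has probability at most $2e^{-4}$. So Lemma~\ref{l:edge} applies at level $v$ to every edge of $\tilde J$. Changing the level to $u$ proves the first statement.

For the dual, let $T\subset I$ have $A(T)\ge u$. By \eqref{e:inactive}, some site $x$ is $(u-2)$-active in $T$. Let $T_1=[p,q]\subset T$ be the largest interval around $x$ with $B[p,x],B[x,q]\le u+2\log n$. By \eqref{e:tails}, the process in $T$ started from $x$ leaves $T_1$ before time $e^{u-2}$ with probability at most $2e^{-2}n^{-2}\le1/(16n)$. Hence $A(T_1)\ge u-C\log n$. By Lemma~\ref{l:site}, $B(T_1)\le u+C\log n$.

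Put $v=A(T_1)-2C_1-3$, and let $\tilde T$ be the hull of the sites that are $v$-active in $T_1$. Such sites exist by \eqref{e:inactive}. The endpoints of $\tilde T$ are $B$-cut-points of $I$ at level $u$, by Lemma~\ref{l:site} at level $\min\{u,v\}$.

The two remaining parts of $T_1$ have no active sites, so they have $A\le v+1$. The union bound above shows that Lemma~\ref{l:edge} applies, in $T_1$ and at level $v$, to the edges adjacent to $\tilde T$. Therefore
\[
A(T_1)-v\le(A(\tilde T)-v)^++2+2C_1 .
\]
This forces $A(\tilde T)>v\ge u-\kappa$.
\end{proof}

We record two further consequences of \eqref{e:tails}. If $l<0<r$ and $t\ge1$, then
\begin{equation}\label{e:seal}
P(\tau>t)\le e^{A[l,r]}/t+te^{-B[l,0]}+te^{-B[0,r]}.
\end{equation}
Next, take a finite or infinite sequence $I_0\subset I_1\subset\cdots$ and times with $t_0\ge1$ and $t_{j+1}\ge2t_j$. Ask for a path in $I_j$ during $[0,t_{j+1}]$ and, for $j\ge1$, a rung of $I_j$ during $[t_{j-1},t_j]$. By (R), there is then a path that stays in $I_0$ during $[0,t_0]$ and lasts until $\sup_j t_j$. These requirements fail with probability at most
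\begin{equation}\label{e:ladder}
\sum_j\big(t_{j+1}e^{-A(I_j)}+4e^{B(I_j)}/t_j\big).
\end{equation}

\section{The renormalization step}\label{s:ren}

We keep the conventions of Section~\ref{s:cut}. We enlarge $C_0$ so that its lemmas hold, with the same $\kappa$, whenever $\|I\|\le n^4$.

A \emph{chain} is a sequence of intervals $T_0,\dots,T_k$, each ending no later than the next begins. With $a_i=A(T_i)$ and $b_i=B(T_{i-1}\vee T_i)$, put
\[
\Sigma=\sum_{i=0}^ka_i-\sum_{i=1}^kb_i,\qquad D=\max_{1\le i\le j\le k}\big(b_i-a_i+b_{i+1}-\dots-a_{j-1}+b_j\big).
\]
The \emph{value} of the chain is $\Sigma-3\kappa k$. Let $F[p,q]$ be the largest value of a chain with $T_0=\{p\}$ and $T_k=\{q\}$. An optimal chain repeats no term, so it has at most $2n$ terms. Define dual values and $F^*$ dually. Concatenation shows that $F$ and $F^*$ are superadditive.

\begin{lemma}\label{l:chain}
A chain with hull $I$ satisfies $A(I)\ge\Sigma-3\kappa k$ and, if $k\ge1$, $B(I)\le D+3\kappa k$. The dual statement also holds. Moreover,
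\[
F\le A,\qquad F^*\le B,\qquad F+F^*\le12\kappa .
\]
\end{lemma}

\begin{proof}
For $k\le1$ use Lemma~\ref{l:merge}. For $k\ge2$, find the smallest of $b_1,a_1,\dots,a_{k-1},b_k$.
\begin{itemize}
\item If it is $a_i$, delete $T_i$. By \eqref{e:overlap}, the new $b$-term is at most $b_i-a_i+b_{i+1}+\kappa$.
\item If it is $b_i$, replace $T_{i-1},T_i$ by their hull. By Lemma~\ref{l:merge}, the new $a$-term is at least $a_{i-1}-b_i+a_i-\kappa$. By \eqref{e:overlap}, each neighbouring $b$-term grows by at most $\kappa$.
\end{itemize}
In both cases the hull is unchanged, $\Sigma$ falls by at most $3\kappa$, and $D$ grows by at most $3\kappa$. Induction proves the first statement. The dual has the same proof, and $F\le A$ and $F^*\le B$ follow.

For the last inequality, extend the environment of $I$ on each side by an edge of weight $d=20n^2$, inserting a site of weight $0$ if necessary. Call the result $\hat I$. Adding the two new pieces to an optimal dual chain gives $B(\hat I)\ge2d+F^*(I)-6\kappa$.

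Adding the two endpoints of $\hat I$ to an optimal chain gives $B(\hat I)\le2d-F(I)+6\kappa$. Indeed, $d$ exceeds the sum of all other terms, so $D$ is the full alternating sum. The two bounds give the claim.
\end{proof}

To reverse these inequalities we need a measure of complexity. Attach independent uniform variables $U_J\in[0,1]$ to the intervals of positive length, and define the \emph{$B$-score} of $J$ as
\[
B(J)-20\kappa\log_2(2|J|)+U_J .
\]
The \emph{$B$-peak} of $I$ is its subinterval $J$ of largest score. With $\rho=\kappa\log n$, it satisfies
\begin{equation}\label{e:peak}
B(J)\ge B(I)-C\rho,\qquad |J'|\ge|J|/2\ \text{ whenever $J'\subset J$ and $B(J')>B(J)-19\kappa>0$.}
\end{equation}
The $A$-peak is defined dually.

Fix an ambient interval $Q$ with at most $n$ cells. Let $N$ be the largest $k$ for which there are intervals $Q\supset I_0\supset\dots\supset I_k$ such that, for each $i<k$, at least half the length of one of the two peaks of $I_i$ lies outside $I_{i+1}$.

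\begin{lemma}\label{l:tight}
If $\|Q\|\le n$, then for every $I\subset Q$,
\[
F(I)+F^*(I)\ge-C\rho(N+1),\qquad \max_{I'\subset I}F(I')\ge A(I)-C\rho(N+1).
\]
The dual of the second inequality also holds.
\end{lemma}

\begin{lemma}\label{l:records}
In an environment as in Theorem~\ref{t:3}, for deterministic $Q$ and $n$, and all $t\ge1$, we have $\P(N>Ct\log^2n)\le n^{-t-2}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:tight}]
Write $R=\max\{A,B\}$. Let $M(I)$ be the largest value of a chain in $I$ whose first term is the left endpoint of $I$. Define $M^*$ dually. Both are nonnegative.

\emph{Step 1. We show that $M+M^*\ge R-C\rho(N+1)$.} If $I=[p,q]$ is split into a left part $I'$ and a right part $I''$, then
\begin{equation}\label{e:append}
M(I)\ge M(I')+(A(I'')-B(I)-3\kappa)^+,\qquad M^*(I)\ge M^*(I').
\end{equation}
The claim is trivial for a point. Otherwise let $T$ and $J$ be the $A$-peak and the $B$-peak of $I$. By duality assume $A(T)\ge B(J)$, so that $R(I)\le A(T)+C\rho$. If $B(J)\le20\kappa$, then \eqref{e:append} with $I'=\{p\}$ gives $M(I)\ge R(I)-C\rho$, and we stop.

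Otherwise apply Lemma~\ref{l:split} to $J\subset I$ with $u=B(J)-10\kappa$, and write $\tilde J=[y,y']$. By \eqref{e:peak}, $|\tilde J|\ge|J|/2$. There are two cases.
\begin{itemize}
\item If $A[p,y]\ge u$, split $I$ at $y$. Then $I''$ contains half of $J$. By \eqref{e:cut}, $A(I)\le A(I')+(A(I'')-u)^++\kappa$.
\item If $A[p,y]<u$, split $I$ at $y'$. Then $R(I')\ge B(\tilde J)\ge u-\kappa$, while cutting at $y$ gives $A(I')\le u+2\kappa$. Since $A(T)\ge u+10\kappa$, cutting at $y'$ gives $A(T\cap I'')\ge A(T)-3\kappa$. By the dual of \eqref{e:peak}, $I''$ contains half of $T$.
\end{itemize}
In both cases $R(I)\le R(I')+(A(I'')-u)^++C\rho$. Since $u\ge B(I)-C\rho$, \eqref{e:append} yields
\[
(M+M^*-R)(I)\ge(M+M^*-R)(I')-C\rho .
\]
Repeat with $I'$. By the definition of $N$, this stops after at most $N$ splits.

\emph{Step 2. The first inequality.} We claim that $I$ has a split with
\begin{equation}\label{e:sum}
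R(I')+R(I'')\ge A(I)+B(I)-14\kappa .
\end{equation}
By duality assume $A(I)\ge B(I)$. If $B(I)\le10\kappa$, split at an endpoint. Otherwise apply Lemma~\ref{l:split} with $J=I$ and $u=B(I)-10\kappa$. By \eqref{e:three}, one side of $\tilde J=[y,y']$ has $A>u$, say the right one. Split at $y'$. Then $R(I')\ge u+(A[p,y]-u)^+-\kappa$, and \eqref{e:three} gives \eqref{e:sum}.

Let $\bar M,\bar M^*$ be the mirror images of $M,M^*$. Joining chains gives
\[
F(I)\ge M(I')+\bar M(I'')-B(I)-3\kappa .
\]
Add the dual inequality, and use Step 1, its mirror image and \eqref{e:sum}.

\emph{Step 3. The second inequality.} Start with the one-term chain $I$, of value $A(I)$. We modify its last term $T$ until it is a point. Note that shrinking a term increases no $b_i$.

First shrink $T$ by the dual of Lemma~\ref{l:split} at level $A(T)$. This costs at most $\kappa$ and ensures $B(T)\le A(T)+2\kappa$. If $T$ is now a point, stop. Otherwise let $J$ be its $B$-peak. If $B(J)\le20\kappa$, append the right endpoint of $T$, at cost at most $C\rho$, and stop.

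In the remaining case apply Lemma~\ref{l:split} to $J\subset T$ with $u=B(J)-10\kappa\le A(T)-8\kappa$. Replace $T$ by those of the two sides of $\tilde J$ that have $A>u$. By \eqref{e:three} and \eqref{e:peak}, there is at least one such side, and the value falls by at most $C\rho$. The new last term misses half of $J$. So, when we repeat the procedure, this case occurs at most $N$ times.

Finally treat the first term in the same way. We obtain a chain from a point to a point, of value at least $A(I)-C\rho(N+1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:records}]
Fix one of the two scores and a power of two $m\in[1,n]$. Let $Y_j$ be the largest score of a subinterval of the window $[jm,(j+2)m]$. For each parity of $j$, these variables are i.i.d.\ with a continuous law.

Consider a sequence $I_0\supset\dots\supset I_k$ as in the definition of $N$, and a point $z\in I_k$. To each step whose peak is of the chosen type and has length in $[m/2,m]$, assign a window containing that peak. The parts discarded at different steps are disjoint and have length at least $m/4$. So each window is assigned at most $8$ times.

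At most two windows contain $z$ in their interior. Suppose window $j$ is assigned to step $i$ and lies on one side of $z$. The windows of the same parity lying between $z$ and window $j$ are contained in $I_i$, so their scores do not exceed that of the peak. Hence $Y_j$ is a record of its parity sequence, read outwards from $z$.

The number $r$ of records among at most $n$ continuous i.i.d.\ variables is a sum of independent Bernoulli variables with parameters $1/i$. Thus $\E2^r\le n+1$. There are $O(n\log n)$ choices of score, $m$, $z$, parity and direction. With probability at least $1-n^{-t-2}$, all of them have at most $Ct\log n$ records. Summing over $m$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:3}]
Define $W(I)$ as $F(I)$ computed with $n=\|I\|$, and $W^*(I)$ likewise from $F^*$. As a maximum over finitely many chains, $W(I)$ is continuous in the weights.

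Now fix $Q$, compute $F,F^*$ and $N$ with $n=\lceil\|Q\|\rceil$, and put $e=C\rho(N+1)$. On subintervals of $Q$, Lemmas~\ref{l:chain} and~\ref{l:tight} give $|F+F^*|\le e$. Both functions are superadditive, so $F$ is additive up to $2e$. The same lemmas give the formulas for $A$ and $B$, with $F$ in place of $W$, up to $2e$. A site satisfies $\omega_c-6\kappa\le F(c)\le\omega_c$, and the dual holds for an edge. Lowering $\kappa$ increases all values, so
\[
F\le W\le12\kappa-W^*\le12\kappa-F^*\le F+2e .
\]
Thus $\Err(Q)\le C(N+1)\log^4n$. Apply Lemma~\ref{l:records} and sum over the possible values of $n$.
\end{proof}

\section{Control of the environment, drift and fluctuations}\label{s:env}

Let $V(x)=W[0,x]$ for $x\ge0$ and $V(x)=-W[x,0]$ for $x<0$, extended from $\frac12\Z$ as a step function. For a function $f$, write
\[
\rise_If=\sup_{x\le y\text{ in }I}\big(f(y)-f(x)\big),\qquad \drop_If=\rise_I(-f).
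\]
Put $\Err_L=\Err([-L,L])$. By Theorem~\ref{t:3}, for all $I\subset[-L,L]$ and $q<\infty$,
\begin{equation}\label{e:V}
|A(I)-\rise_IV|,\ |B(I)-\drop_IV|\le2\Err_L,\qquad (\E\Err_L^q)^{1/q}\le C_q\log^6\E\|[-L,L]\| .
\end{equation}
From now on constants may depend on $\Lambda$ and on the laws of $X_0,\xi_0$. They are locally uniform in $\lambda$. After Lemma~\ref{l:drift} we fix $\Lambda>\max\{1,\lambda_c\}$ and take $\lambda$ near $\lambda_c$.

\begin{lemma}\label{l:drift}
There is a continuous function $\mu(\lambda)$ such that $V(x)/x\to\mu$ almost surely as $|x|\to\infty$. We have $\theta>0$ if $\mu>0$, and $\theta=0$ if $\mu<0$. Moreover $0<\lambda_c<\infty$ and $\mu(\lambda_c)=0$.
\end{lemma}

\begin{lemma}\label{l:limit}
Assume the hypotheses of Theorem~\ref{t:1}, or those of Theorem~\ref{t:2} with $\gamma=2$. For $1<p<\gamma$, the variables $L^{-1/\gamma}\sup_{|x|\le L}|V(x)-\mu x|$ are bounded in $L^p$. As $L\to\infty$ and $\lambda\to\lambda_c$, the process $L^{-1/\gamma}(V(Lx)-\mu Lx)$ converges in law, in the Skorokhod topology, to a two-sided process $Z$. If $\gamma<2$, then $Z$ is as in Theorem~\ref{t:1}. If $\gamma=2$, it is a Brownian motion of variance $\sigma^2\ge0$.
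\end{lemma}

\begin{lemma}\label{l:zero}
If $\gamma=2$ and $\sigma=0$, then $\E_{\lambda_c}[A[0,L]+B[0,L]]=O(\log^7L)$, and $\exp(X_0^{1/8})$ and $\exp(\xi_0^{1/8})$ are integrable.
\end{lemma}

\begin{lemma}\label{l:linear}
Under the hypotheses for \eqref{e:order}, $\mu(\lambda)=(\lambda-\lambda_c)^{1+o(1)}$ as $\lambda\downarrow\lambda_c$.
\end{lemma}

The proofs use a dyadic decomposition. For a dyadic interval $I$ of length at least $2$, with halves $I',I''$, let $\Delta(I)=W(I)-W(I')-W(I'')$. For length $1$, let $\Delta(I)=W(I)-S(I)$. Put $m_j=2^{-j}\E\Delta[0,2^j]$ and
\[
\mu^0=\E S[0,1],\qquad\mu=\mu^0+\sum_{j\ge0}m_j,\qquad V_j(x)=\sum_{I\subset[0,x]\text{ dyadic},\ |I|=2^j}\Delta(I)-m_jx .
\]
Split $[0,x]$ into maximal dyadic intervals and at most one further cell. For $0\le x\le L$ and $L\ge2$, telescoping gives
\begin{equation}\label{e:dyadic}
V(x)-\mu x=\big(S[0,x]-\mu^0x\big)+\sum_{j\ge0}V_j(x)+O(\Err_L\log L).
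\end{equation}
The summands of $V_j$ are i.i.d. So \eqref{e:V} and Doob's inequality give
\begin{equation}\label{e:levels}
\Big(\E\sup_{x\le L}|V_j(x)|^2\Big)^{1/2}\le C(j+1)^6\sqrt{2^{-j}L},\qquad \big|\E W[0,2^j]-2^j\mu\big|\le C(j+1)^6 .
\end{equation}
The same holds to the left of the origin.

\begin{proof}[Proof of Lemma~\ref{l:drift}]
The almost sure limit follows from \eqref{e:dyadic}, the strong law for $S$, and Borel--Cantelli along $L=2^i$. By \eqref{e:V},
\begin{equation}\label{e:mu}
\mu=\lim_{L\to\infty}\big(A[0,L]-B[0,L]\big)/L .
\end{equation}
In particular $\mu$ does not depend on $\Lambda$. Each $m_j$ is continuous in $\lambda$, by the continuity of $W$ and uniform integrability. The series converges locally uniformly, so $\mu$ is continuous.

If $\mu>0$, then $A[-L,L]\sim2\mu L$ and $B[-L,L]=o(L)$. Use \eqref{e:ladder} with
\begin{equation}\label{e:super}
I_j=[-2^jL,2^jL],\qquad\log t_j=2^{j-1}\mu L
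\end{equation}
and $L$ large. Some site then starts an infinite path with positive probability, so $\theta>0$. If $\mu<0$, use \eqref{e:seal} with $r=-l=L\to\infty$ and $\log t=|\mu|L/2$. This gives $\theta=0$.

Finally, taking $\Lambda=\max\{1,\lambda\}$ in \eqref{e:V} gives $\mu=\log\lambda+O(\log^6(2+|\log\lambda|))$. So $\mu$ takes both signs, and the last assertions follow.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:limit}]
The centred walk $S[0,x]-\mu^0x$ has steps $X_x-\xi_x-\E(X_0-\xi_0)$. It satisfies the classical invariance principle and the corresponding $L^p$ bound. By \eqref{e:levels}, the rest of \eqref{e:dyadic} is $O(\sqrt L)$ in $L^2$. This proves the moment bound and the case $\gamma<2$.

Let $\gamma=2$. The levels $j>i$ contribute at most $C2^{-i/3}\sqrt L$ in $L^2$. At multiples of $2^i$, the walk and the levels $j\le i$ add up to a random walk whose steps are centred copies of $W[0,2^i]$. These steps are $L^2$-continuous in $\lambda$. Apply Donsker's theorem and then let $i\to\infty$. The limiting variance is $\sigma^2=\lim_i2^{-i}\operatorname{Var}_{\lambda_c}W[0,2^i]$.
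\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:zero}]
The standard deviations $s_j$ of $W[0,2^j]$ satisfy $|s_{j+1}-\sqrt2s_j|\le C(j+1)^6$. If $\sigma=0$, summing from $j$ to infinity gives $s_j\le C(j+1)^6$. By \eqref{e:levels} and $\mu=0$, the means obey the same bound. So for each $I\subset[0,L]$, the $L^2$ norm of $W(I)$ is at most $u_0=C\log^7L$.

Let $u\ge2u_0$, and consider the first $x\le L$ with $|V(x)|>3u$. Given this point, $|W[x,L]|\le u$ with probability at least $1/2$, by independence. Hence
\[
\P\Big(\max_{0\le x\le L}|V(x)|>3u\Big)\le2\P\big(|V(L)|+\Err_L>2u\big).
\]
Integrating and using \eqref{e:V} proves the first claim.

Every weight in $[0,L]$ is at most $A[0,L]+B[0,L]$. It follows that $\P(\omega_c>C\log^7L)\le1/L$ for all large $L$, which gives the second claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:linear}]
Consider two laws for the edge weights, with bounded means and total variation distance at most $\varepsilon$. Couple them optimally, independently over edges. Let $L$ be a power of two of order $1/\varepsilon$, and cut $[0,L]$ at the edges where the environments differ. The two values of $(W-S)[0,L]$ differ by at most $C(\Err_L+\Err_L')$ times the number of such edges. That number has bounded second moment. So \eqref{e:V} and \eqref{e:levels} show that
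\begin{equation}\label{e:tv}
\text{the two values of $\mu-\mu^0$ differ by at most }C\varepsilon\log^6(1/\varepsilon).
\end{equation}

Let $g$ be the density of $\xi_0$ and let $\delta=\log(\lambda/\lambda_c)$. Passing from $\lambda_c$ to $\lambda$ replaces $\xi_0$ by $\xi_0-\delta$, at total variation distance $O(\delta)$. Hence $\mu(\lambda)\le C\delta\log^6(1/\delta)$.

For the lower bound put $h=\log^7(1/\delta)$ and $\varepsilon=\delta g(4h)$. The monotone density theorem gives $\varepsilon=\delta^{1+o(1)}$. Obtain $\xi'$ from the law of $\xi_0$ by moving mass $\varepsilon$ from $[2h,3h]$ to the point $h$. Then $\xi'$ stochastically dominates $\xi_0-\delta$, and $\E\xi'\le\E\xi_0-\varepsilon h$. By \eqref{e:mu}, $\mu$ is nonincreasing in the edge weights. So \eqref{e:tv} gives $\mu(\lambda)\ge\varepsilon h-C\varepsilon\log^6(1/\varepsilon)\ge\varepsilon$ for small $\delta$.
\end{proof}

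\section{Growth in a stable landscape}\label{s:stable}

Assume that $Z$ is nondegenerate, and let $Z_+,Z_-$ be independent copies of it on $[0,\infty)$. Their running suprema are continuous. For each excursion below the supremum, record the level $m$ of the supremum and the depth $d$ of the excursion.

On each side the pairs $(m,d)$ form a Poisson process, in which depths larger than $d$ occur at rate $(\gamma-1)/d$ per unit of $m$. Indeed, this rate is the logarithmic derivative of the scale function, which is proportional to $d^{\gamma-1}$; see \cite[Chapter VII]{Bertoin} and \cite[Section 8.2]{Kyp}.

Given $x>0$, start with $m_+=m_-=0$, and call $H=x+m_++m_-$ the \emph{height}. We explore the two sides in alternate stages. In a stage, we increase the level on the current side until we meet an excursion with $d>H$, which \emph{blocks} that side. If the excursion that last blocked the other side is still deeper than $H$, we stop. Otherwise we pass that excursion, if there is one, and begin a stage on the other side. Let $H_\infty$ be the final height.

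\begin{lemma}\label{l:stable}
For $y\ge x$, we have $c(x/y)^\beta\le\P(H_\infty\ge y)\le C(x/y)^\beta$.
\end{lemma}

\begin{proof}
Put $a=\gamma-1$. The increments of $\log H$ in successive stages are independent exponential variables of rate $a$. At each block, $\log(d/H)$ is an independent exponential variable of rate $1$. So a stage other than the first, given that its increment is $t$, is the last with probability $e^{-t}$. For small $s$,
\[
\E\Big(\frac{H_\infty}x\Big)^s=\frac a{a-s}\cdot\frac a{a+1-s}\sum_{i\ge0}\Big(\frac a{a-s}-\frac a{a+1-s}\Big)^i=\frac{a^2}{s^2-(2a+1)s+a^2}.
\]
Thus $\log(H_\infty/x)$ is a sum of two independent exponential variables, whose rates are the two distinct roots of the denominator. The smaller root is \eqref{e:beta}.
\end{proof}

Every excursion that has been passed had depth at most the height at that moment. Consequently,
\begin{equation}\label{e:range}
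-(x+m_\mp)\le Z_\pm\le m_\pm\quad\text{on the part already passed.}
\end{equation}

Call a pair of functions $(z_+,z_-)$ \emph{$(x,K,\eta)$-sealed} if there are $h\le K$ and $r_+,r_-$ in their domains such that, for both signs,
\[
x+\sup_{[0,r_+]}z_++\sup_{[0,r_-]}z_-<h-\eta,\qquad\rise_{[0,r_\pm]}z_\pm<h-\eta,\qquad\drop_{[0,r_\pm]}z_\pm>h+\eta .
\]

\begin{lemma}\label{l:sealed}
Let $\varepsilon\in(0,1)$, let $K$ be large, and let $x\ge1$. With probability at least $1-CxK^{-\beta+\varepsilon}$, the restrictions of $Z_\pm$ to $[0,K^\gamma/2)$ are $(x,K,\eta)$-sealed for some $\eta>0$, with $r_\pm$ continuity points.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:stable} we may assume $H_\infty<K^{1-\varepsilon}$. Choose $h'\in(H_\infty,K^{1-\varepsilon})$ smaller than both final blocking depths. Let $r'_\pm$ be the first time at which the blocking excursion has depth at least $h'$.

We claim that $\rise_{[0,r'_\pm]}Z_\pm<h'$. By \eqref{e:range}, a rise larger than $H_\infty$ must start inside the blocking excursion, at depth between $H_\infty$ and $h'$. From the first such time until $r'_\pm$, the excursion stays at a positive distance from the supremum. This proves the claim.

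The drop on $[0,r'_\pm]$ is at least $h'$. By right-continuity, we may take $r_\pm$ slightly larger than $r_\pm'$, and $h$ slightly smaller than $h'$.

Finally, $|Z_\pm|\le K^{1-\varepsilon}$ before $r'_\pm$. By scaling and the Markov property, this persists for a time $K^\gamma/2$ with probability at most $C\exp(-cK^{\varepsilon\gamma})$.
\end{proof}

\section{Proof of Theorems~\ref{t:1} and~\ref{t:2}}\label{s:proof}

If $\gamma=2$ and $\sigma=0$, Lemma~\ref{l:zero} and Jensen's inequality give alternative (i) of Theorem~\ref{t:2}. The same lemma excludes this case under the tail hypothesis of either theorem.

Assume from now on that $Z$ is nondegenerate. Then \eqref{e:psi} follows from \eqref{e:tails}, \eqref{e:V} and Lemmas~\ref{l:drift} and~\ref{l:limit}. It is incompatible with (i). It remains to prove \eqref{e:decay} and \eqref{e:order}.

Fix a small $\varepsilon>0$ and then a large integer $K$. Put
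\[
h_k=K^k,\qquad L_k=\lceil h_k^\gamma\rceil,\qquad Q_k=[-L_k,L_k],\qquad T_k=e^{3h_k}.
\]
We realize the convergence in Lemma~\ref{l:limit} almost surely, by Skorokhod's representation. Strict inequalities for finitely many rises and drops of $Z$, on intervals whose endpoints are continuity points, then pass to the rescaled potential.
\medskip

\noindent{\bf Lower bound in \eqref{e:decay}.}
Let $G_k$ be the event that:
\begin{itemize}
\item during $[0,T_k]$, $Q_k$ has a rung, and each of $[-L_k,0]$ and $[0,L_k]$ contains a path;
\item some path stays in $Q_k$ during $[0,T_k]$ and lasts until $T_{k+1}$.
\end{itemize}
On $G_k$, $\tau\ge T_k$ implies $\tau\ge T_{k+1}$. Indeed, a path from the origin either stays in $Q_k$, or first meets one of the two paths in the halves and can follow it. By (R), it is then joined to the path in the second item.

To estimate $\P_{\lambda_c}(G_k)$, consider the event
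\[
\drop_{[-1,1]}Z<1,\qquad Z(1)>4,\qquad Z(-1)<-4 .
\]
It has positive probability. This is clear for Brownian motion. For $\gamma<2$, condition on the absence of jumps of size larger than a small constant. What remains is a large positive drift plus a martingale of small variance.

Independently of this event, run the exploration with $x=1$ on $Z_\pm(y)=\pm\big(Z(\pm(1+y))-Z(\pm1)\big)$. Suppose $H_\infty>3K+1$. For $0\le j\le3K$, let $I_j\supset[-1,1]$ be the interval explored when $H=j+1$. Then $\rise_{I_j}Z>j+8$.

By \eqref{e:range}, at every moment $Z$ takes values in $[Z(l)-1,Z(r)+1]$ on the explored interval $[l,r]$. Passing an excursion of depth $d\le H$ therefore creates no drop larger than $d+1$. Hence $\drop_{I_j}Z\le j+2$.

Apply \eqref{e:ladder} to the intervals $L_kI_j$, rounded to $\frac12\Z$, with $\log t_j=(j+3)h_k$. Use \eqref{e:tails} for the first item of $G_k$. By \eqref{e:V} and Lemma~\ref{l:stable},
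\[
\liminf_{k\to\infty}\P_{\lambda_c}(G_k)\ge cK^{-\beta},
\]
with $c$ independent of $K$. So $\P_{\lambda_c}(G_k)\ge K^{-\beta-\varepsilon}$ for all $k\ge k_1$, say.

Let $G$ be the event that the origin does not recover before $T_{k_1}$. All these events increase with the arrows and decrease with the recoveries. The Harris--FKG inequality, applied first to the marks and then to the environment, gives
\begin{equation}\label{e:lower}
\P_{\lambda_c}(G\cap G_{k_1}\cap\dots\cap G_n)\ge c'h_n^{-\beta-\varepsilon},
\end{equation}
with $c'>0$ independent of $n$. On this event $\tau\ge T_{n+1}$. As $\varepsilon$ is arbitrary, the lower bound follows.
\medskip

\noindent{\bf Upper bound in \eqref{e:decay}.}
We prove more. There is $\delta_0>0$ such that, for all large $n$,
\begin{equation}\label{e:upper}
\P_\lambda(\tau>e^{h_n})\le h_n^{-\beta+5\varepsilon}\quad\text{whenever }|\lambda-\lambda_c|+|\mu(\lambda)|h_n^{\gamma-1}\le\delta_0 .
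\end{equation}
For $0\le y\le L_{k+1}/L_k-1$, define the step functions
\[
z_+^k(y)=W[L_k,(1+y)L_k]/h_k,\qquad z_-^k(y)=W[-(1+y)L_k,-L_k]/h_k .
\]
They depend only on the weights in $Q_{k+1}\setminus Q_k$. Let $D_k(x)$ be the event that they are \emph{not} $(x,K,h_k^{-1/2})$-sealed. Let $Y_k=1+(\rise z_+^k+\rise z_-^k)/K$. We claim that, for large $k<n$ and small $\delta_0$,
\begin{equation}\label{e:lyap}
\E_\lambda\big[(x/K+Y_k)\mathbf 1_{D_k(x)}\big]\le K^{-\beta+3\varepsilon}x\qquad\text{for all }x\ge1 .
\end{equation}

As $k\to\infty$ and $\delta_0\to0$, Lemma~\ref{l:limit} shows that $z^k_\pm$ converge to $Z_\pm$ and that $Y_k$ is uniformly integrable. By scaling, the limit of $Y_k$ is dominated by $1$ plus two copies of $\rise_{[0,1]}Z$. This variable has exponential tails, by the Markov property and the absence of positive jumps.

So eventually $\E Y_k\le C$, with $C$ independent of $K$. This proves \eqref{e:lyap} for $x\ge K^\beta$. For $x<K^\beta$, the left side is at most
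\[
x/K+K^\varepsilon\,\P\big(D_k(\lceil x\rceil)\big)+\E\big[Y_k\mathbf 1_{Y_k\ge K^\varepsilon}\big].
\]
The last term is eventually below $1/K$. Lemma~\ref{l:sealed} bounds the middle term by $CxK^{-\beta+2\varepsilon}$, for each of the finitely many values of $\lceil x\rceil$. This proves \eqref{e:lyap}.

Put $k_0=\lceil\varepsilon n\rceil$ and define
\[
\chi_{k_0}=1+h_{k_0}^{-1}\rise_{Q_{k_0}}V,\qquad\chi_{k+1}=\chi_k/K+Y_k .
\]
Then $\chi_k\ge1$, $\E\chi_{k_0}\le C$, and $\chi_k$ is independent of $z_\pm^k$. Iterating \eqref{e:lyap} gives
\[
\P_\lambda\big(D_k(\chi_k)\text{ for all }k_0\le k<n\big)\le CK^{(-\beta+3\varepsilon)(n-k_0)}.
\]

By \eqref{e:V}, outside an event of probability $o(1/h_n)$ we have $\Err_{L_{k+1}}\le\sqrt{h_k}/20$ for all these $k$. Induction then gives $\rise_{Q_k}V\le\chi_kh_k$. If moreover some $D_k(\chi_k)$ fails, the sealing provides $l<0<r$ and $h\le K$ with
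\[
A[l,r]\le hh_k-\tfrac12\sqrt{h_k},\qquad B[l,0],\,B[0,r]\ge hh_k+\tfrac12\sqrt{h_k}.
\]
In such an environment \eqref{e:seal} gives $P(\tau>e^{h_n})\le3\exp(-\frac12\sqrt{h_{k_0}})$. This proves \eqref{e:upper}. Taking $\lambda=\lambda_c$ completes \eqref{e:decay}, and with it Theorem~\ref{t:2}.
\medskip

\noindent{\bf Proof of \eqref{e:order}.}
Let $h_*=\mu(\lambda)^{-1/(\gamma-1)}$. By Lemma~\ref{l:linear}, it suffices to show that $\theta(\lambda)=h_*^{-\beta+o(1)}$. The upper bound follows from \eqref{e:upper}, with $n$ the largest integer such that $h_n\le h_*^{1-\varepsilon}$.

For the lower bound, let $n$ be the smallest integer with $h_n\ge h_*^{1+\varepsilon}$. Then $\mu L_n/h_n\to\infty$ as $\lambda\downarrow\lambda_c$. By Lemma~\ref{l:limit}, \eqref{e:V} and Markov's inequality, with probability tending to one,
\[
\sup_{|x|\le2^jL_n}|V(x)-\mu x|+\Err_{2^jL_n}\le2^j\mu L_n/100\qquad\text{for all }j\ge0 .
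\]
Use \eqref{e:ladder} with the choices \eqref{e:super} and $L=L_n$. With $\P_\lambda$-probability tending to one, some infinite path stays in $Q_n$ during $[0,T_n]$.

On the event in \eqref{e:lower}, the origin is joined to any such path, by the first item of $G_n$ and (R). That event is at least as likely under $\P_\lambda$ as under $\P_{\lambda_c}$. The Harris--FKG inequality therefore gives $\theta(\lambda)\ge\frac12c'h_n^{-\beta-\varepsilon}$ for $\lambda$ close to $\lambda_c$. Letting $\varepsilon\downarrow0$ completes the proof of Theorem~\ref{t:1}.\qed

\begin{thebibliography}{99}

\bibitem{Bertoin} J. Bertoin, \emph{L\'evy Processes}, Cambridge University Press, 1996.

\bibitem{BDS} M. Bramson, R. Durrett and R. H. Schonmann, The contact process in a random environment, \emph{Ann. Probab.} 19 (1991), 960--983.

\bibitem{Cheliotis} D. Cheliotis, Diffusion in random environment and the renewal theorem, \emph{Ann. Probab.} 33 (2005); arXiv:math/0310306.

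\bibitem{CGH} O. Collin, G. Giacomin and Y. Hu, Infinite disorder renormalization fixed point for the continuum random field Ising chain, arXiv:2305.12413.

\bibitem{Fisher} D. S. Fisher, Critical behavior of random transverse-field Ising spin chains, \emph{Phys. Rev. B} 51 (1995), 6411.

\bibitem{GHLM} P. A. Gomes, M. R. Hil\'ario, B. N. B. de Lima and T. Mountford, The extinction of the contact process in a one-dimensional random environment with long-range interactions, arXiv:2506.17444.

\bibitem{ABHarris} A. B. Harris, Effect of random defects on the critical behaviour of Ising models, \emph{J. Phys. C} 7 (1974), 1671.

\bibitem{HSST} M. R. Hil\'ario, M. S\'a, R. Sanchis and A. Teixeira, Phase transition for percolation on a randomly stretched square lattice, \emph{Ann. Appl. Probab.} 33 (2023).

\bibitem{HIV1} J. Hooyberghs, F. Igl\'oi and C. Vanderzande, Strong disorder fixed point in absorbing state phase transitions, \emph{Phys. Rev. Lett.} 90 (2003), 100601.

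\bibitem{HIV2} J. Hooyberghs, F. Igl\'oi and C. Vanderzande, Absorbing state phase transitions with quenched disorder, \emph{Phys. Rev. E} 69 (2004), 066140.

\bibitem{JLM} B. Jahnel, L. L\"uchtrath and C. M\"onch, Phase transitions for contact processes on one-dimensional networks, arXiv:2501.16858.

\bibitem{Juhasz} R. Juh\'asz, Infinite-disorder critical points of models with stretched exponential interactions, \emph{J. Stat. Mech.} (2014).

\bibitem{KLRKI} D. Karevski, Y.-C. Lin, H. Rieger, N. Kawashima and F. Igl\'oi, Random quantum magnets with broad disorder distribution, \emph{Eur. Phys. J. B} 20 (2001), 267.

\bibitem{Kyp} A. E. Kyprianou, \emph{Fluctuations of L\'evy Processes with Applications}, 2nd ed., Springer, 2014.

\bibitem{Lig92} T. M. Liggett, The survival of one-dimensional contact processes in random environments, \emph{Ann. Probab.} 20 (1992), 696--723.

\bibitem{Lig99} T. M. Liggett, \emph{Stochastic Interacting Systems: Contact, Voter and Exclusion Processes}, Springer, 1999.

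\bibitem{NV} C. M. Newman and S. B. Volchan, Persistent survival of one-dimensional contact processes in random environments, \emph{Ann. Probab.} 24 (1996), 411--421.

\bibitem{VD} T. Vojta and M. Dickison, Critical behavior and Griffiths effects in the disordered contact process, \emph{Phys. Rev. E} 72 (2005), 036126.

\end{thebibliography}

\end{document}
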